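\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainTheorem}{Theorem}
\newtheorem{mainCorollary}[mainTheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Ricci Limits of Four-Manifolds without Manifold Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Improving on recent examples in dimensions five and higher, we construct closed 4-manifolds with $\Ric>3$ whose Gromov-Hausdorff limit has no open subset homeomorphic to a manifold. The construction works in every dimension $n\geq4$, and only one dimension is lost in the limit. This settles the last case of the manifold structure problem for Ricci limit spaces: limits of $n$-manifolds with rectifiable dimension $k$ must contain a manifold point precisely when $k\leq2$ or $k=n$. We also produce complete $n$-manifolds of positive Ricci curvature, with volume growth of any order strictly between $n-1$ and $n$, none of whose asymptotic cones has a manifold point.
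\end{abstract}
\maketitle

\section{Introduction}

Several recent works have examined whether a collapsed limit of manifolds with a lower Ricci curvature bound retains any manifold structure. Such a limit of $n$-manifolds has a well-defined rectifiable dimension $k\leq n$ by a theorem of Colding-Naber \cite{CN}, and when $k=n$ an open dense subset is a topological manifold by Cheeger-Colding \cite{CC1}. Naber \cite[Open Problem 3.4]{Naber} asked if this persists when $k<n$. The answer is yes for $k=1$ \cite{KL}, and Bru\`e-Deng \cite{BD} have now shown the same for $k=2$. In the other direction, Hupp-Naber-Wang \cite{HNW} found limits with $(n,k)=(6,4)$ that have no manifold points at all, and Zhou \cite{Zhou1} did so whenever $3\leq k\leq n-2$; see also \cite{Zhou2} for examples with fixed topology. All of these constructions lose at least two dimensions. They leave open the case $k=n-1\geq3$, and with it the problem for limits of 4-manifolds. Our aim here is to settle this case.

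One reason to single out dimension four is that its degenerations are well understood under other hypotheses. Yamaguchi \cite{Yamaguchi} described the collapse of 4-manifolds with a lower sectional curvature bound, and Bru\`e-Pigati-Semola \cite{BPS} determined the topology of tangent cones in noncollapsed 4-dimensional Ricci limits. Moreover, the connected sums $\#_j(S^2\times S^2)$, on which Sha-Yang \cite{SY} found metrics of positive Ricci curvature, are now known to carry Einstein metrics \cite{BL,CS,LS,Ozuch}, and those of \cite{Ozuch} collapse to a disk. We will see that under a positive lower Ricci bound alone, the same manifolds may collapse to a 3-ball with a dense set of holes.

A second reason comes from the large scale geometry of open manifolds with $\Ric\geq0$. If the volume growth is Euclidean then every asymptotic cone is noncollapsed, and so is a manifold on an open dense set. We show that this conclusion can fail completely, for all asymptotic cones at once, as soon as the growth exponent is lowered by any amount.

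The plan of repeated local surgery on a warped product is taken from \cite{HNW}, and the use of holes on whose boundaries the fiber closes off is due to Zhou \cite{Zhou1}. The surgery itself has to be different. In those papers the fiber is a small sphere, whose large curvature conceals the Laplacian of the warping function. A circle has no such curvature, and the warping function must be essentially superharmonic. We therefore take each hole to be a Riemannian Schwarzschild-de Sitter black hole; Schwarzschild surgery along a short circle goes back to Anderson \cite{Anderson}. The difficulty is that a small black hole cannot remain at rest where the warping function has nonzero gradient, and direct gluing at such a point creates an unbounded error in the Ricci tensor. The new step is to remove this gradient at an arbitrary point while keeping the lower Ricci bound. The cost is absorbed by a conformal factor which behaves like the square root of the distance, and which plays a role similar to that of the conical singularities in \cite{HNW}.

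The main results are stated in Section \ref{sec:main}. In Section \ref{sec:horizon} we explain how to shrink the circle in the presence of horizons, and the local surgery is carried out in Section \ref{sec:model}. Compact limits are studied in Section \ref{sec:limit}, and asymptotic cones in Section \ref{sec:cone}.

\section{Background and Main Results}\label{sec:main}

A \emph{Ricci limit of $n$-manifolds} is a pointed Gromov-Hausdorff limit $X$ of complete connected Riemannian $n$-manifolds, without boundary, which have a uniform lower Ricci bound. Along a subsequence the normalized volume measures converge to a measure $\nu$ on $X$. By \cite{CC3,CN} there is a unique integer $k$, the \emph{rectifiable dimension}, such that the tangent cone is $\R^k$ at $\nu$-almost every point. Furthermore, $\nu$-almost all of $X$ is covered by countably many sets that are bi-Lipschitz to subsets of $\R^k$. If the volumes of unit balls tend to zero, then $k\leq n-1$ \cite{CC1}. A \emph{manifold point} is a point having a neighborhood homeomorphic to a Euclidean space or half-space, of any dimension.

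Throughout we assume that $n\geq4$, and write $m=n-1$. Our limit spaces all have the following form.

\begin{definition}
Let $E$ be a connected topological $m$-manifold, possibly with boundary, equipped with a compatible distance. A \emph{perforation} of $E$ is a subspace $E\setminus\bigcup_jD_j$, in which the $D_j$ are the interiors of countably many disjoint closed coordinate balls in the interior of $E$. We require that $\bigcup_jD_j$ is dense, and that for each $\delta>0$ any compact set meets only finitely many $D_j$ of diameter greater than $\delta$.
\end{definition}

These are higher dimensional versions of the Sierpi\'nski carpet. It is shown in Lemma \ref{lem:topology} that for every nonempty open subset $O$ of a perforation $X$, the image of $H_{m-1}(O;\Z)\to H_{m-1}(X;\Z)$ has infinite rank. In particular, a perforation has no manifold points.

\begin{mainTheorem}\label{thm:sphere}
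For each $n\geq4$ and $\eps>0$ there are smooth metrics $g_j$ on the connected sums $\#_j(S^2\times S^{n-2})$, $j\geq1$, with $\Ric_{g_j}>n-1$, which converge in the Gromov-Hausdorff sense to a space $X$ with the following properties.
\begin{enumerate}[(a)]
\item $X$ has rectifiable dimension $n-1$, and lies within Gromov-Hausdorff distance $\eps$ of the unit hemisphere $S^{n-1}_+$.
\item $X$ is homeomorphic to a perforation of $S^{n-1}_+$, and hence has no manifold points.
\end{enumerate}
\end{mainTheorem}

When combined with the positive results mentioned in the introduction, this gives a complete list of the dimensions in which a manifold structure survives.

\begin{mainCorollary}\label{cor:list}
Let $0\leq k\leq d$ be integers. If $k\leq2$ or $k=d$, then every Ricci limit of $d$-manifolds with rectifiable dimension $k$ is a topological manifold on an open dense set. In all other cases there is such a limit with no manifold points. In particular, four is the least dimension in which manifolds with a uniform lower Ricci bound can converge to a space with no manifold points.
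\end{mainCorollary}

The phenomenon is not special to the hemisphere. The next result is the codimension one counterpart of the approximation theorems in \cite{HNW,Zhou1}.

\begin{mainTheorem}\label{thm:dense}
Let $n\geq4$, $\lambda\leq0$, and let $(B,h)$ be a closed connected $(n-1)$-manifold with $\Ric_h>\lambda$. For each $\eps>0$ there are closed $n$-manifolds with $\Ric>\lambda$ converging to a space $X$ of rectifiable dimension $n-1$, which is homeomorphic to a perforation of $B$ and satisfies $d_{GH}(X,B)<\eps$.
\end{mainTheorem}

Recall that an \emph{asymptotic cone} of a complete manifold $(M,g)$ is a pointed limit of $(M,R_i^{-2}g,o)$, where $o\in M$ is fixed and $R_i\to\infty$.

\begin{mainTheorem}\label{thm:cone}
For each $n\geq4$ and $0<\alpha<1$ there is a complete $n$-manifold with $\Ric>0$, and a constant $C$, such that
\begin{equation}\label{eq:growth}
C^{-1}R^{n-1+\alpha}\leq\vol B_R(o)\leq CR^{n-1+\alpha}\quad\text{for all }R\geq1,
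\end{equation}
and such that every asymptotic cone is homeomorphic to one fixed perforation of a closed solid cone in $\R^{n-1}$. Thus no asymptotic cone has a manifold point.
\end{mainTheorem}

By \cite{CC1} the conclusion is impossible when $\alpha=1$. We note that the Betti numbers are unbounded in all of these examples, and that no upper bound on the Ricci curvature is asserted.

\section{Horizons and the Collapsing Circle}\label{sec:horizon}

A \emph{pair} $(h,N)$ on an $m$-manifold consists of a Riemannian metric $h$ and a smooth function $N$, the \emph{lapse}, which is positive in the interior. It determines the $n$-dimensional metric $g=h+N^2d\theta^2$, with $\theta\in\R/2\pi\Z$. The Ricci tensor of $g$ has no mixed components, and its horizontal part and its eigenvalue along the circle are
\begin{equation}\label{eq:ricci}
\cR(h,N)=\Ric_h-N^{-1}\nabla^2N,\qquad\quad \cS(h,N)=-N^{-1}\Delta N.
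\end{equation}
We write $\Ric(h,N)>\lambda$ if $\cR>\lambda h$ and $\cS>\lambda$ in the interior. This condition is unaffected when $N$ is multiplied by a positive constant.

Let $g_S$ be the unit round metric on $S^{m-1}$, and consider pairs of the form
\begin{equation}\label{eq:V}
h_V=V(r)^{-1}dr^2+r^2g_S,\qquad\quad N_V=\sqrt{V(r)}.
\end{equation}
The Ricci eigenvalue of $g$ is $-\frac12V''-\frac{m-1}{2r}V'$ in the $r$ and $\theta$ directions, and is $\frac{m-2}{r^2}(1-V)-\frac1rV'$ along the sphere. It follows that the Schwarzschild-de Sitter potentials \cite{Tangherlini}
\begin{equation}\label{eq:SdS}
V_{\beta,\mu}=1-\beta r^2-\mu r^{2-m},\qquad\beta>0,\quad\mu\geq0,
\end{equation}
give Einstein metrics with $\Ric=m\beta$. When $\mu=0$ the pair is smooth at $r=0$, and will be called a \emph{de Sitter pair}. Observe also that the measure $N_V\,dv_{h_V}$ does not depend on $V$.

A boundary component is a \emph{horizon} if near it the pair is isometric, up to constant factors in $h$ and in $N$, to \eqref{eq:V} near a simple zero of some $V_{\beta,\mu}$. At a horizon we use the smooth structure given by the distance $s$ to the boundary, which does not alter the topology. In \eqref{eq:V} we have $r''(s)=\frac12V'(r)$, $r'(0)=0$, and $N_V=|r'(s)|$. Hence $r$ extends to a smooth even function of $s$, and $N$ to a smooth odd function with $\kappa:=N'(0)>0$. Consequently $h+\kappa^{-2}N^2d\theta^2$ extends to a smooth Einstein metric when each circle over the horizon is collapsed to a point.

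The constants $\kappa$ differ from one horizon to another, and in addition we wish to make the circle short. Both matters are resolved by the next lemma; a similar step for spherical fibers appears in \cite{Zhou1}.

\begin{lemma}\label{lem:close}
Suppose that $\Ric(h,N)>\lambda$, and fix finitely many horizons together with a neighborhood of their union. Let $t>0$ satisfy $t\kappa\leq1$ at each of these horizons, and let $\delta>0$. Then there is a lapse $F$ with $\Ric(h,F)>\lambda$ and
\begin{equation}
tN\leq F\leq tN+\delta,
\end{equation}
such that $F=N/\kappa$ near each of the horizons and $F=tN$ outside the given neighborhood.
\end{lemma}

\begin{proof}
We may treat one horizon at a time, working in a compact collar on which $g$ is Einstein with constant $\Lambda>\lambda$. On this collar $N^{-1}\nabla^2N=\Ric_h-\Lambda h$ is bounded.

Given $0<\eta<1$, choose a smooth function $\Psi$ on $[0,\infty)$ such that $\Psi(x)=x/\kappa$ near $0$, $\Psi'(x)=t$ for large $x$, and
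\[
-\eta\Psi'\leq x\Psi''\leq0.
\]
This is achieved by letting $\log\Psi'$ decrease slowly as a function of $\log x$. Since $\Psi'$ is nonincreasing and $x^\eta\Psi'$ is nondecreasing, integration shows that $q=x\Psi'/\Psi$ lies in $[1-\eta,1]$. Moreover $\Psi(x)-tx$ is nondecreasing, and is eventually equal to a constant $c\geq0$. The functions $\Psi_\sigma(x)=\sigma\Psi(x/\sigma)$ have the same properties, with $c$ replaced by $\sigma c$. For $G=\Psi_\sigma(N)$, concavity yields
\begin{equation}
G^{-1}\nabla^2G=q(N/\sigma)\,N^{-1}\nabla^2N+G^{-1}\Psi_\sigma''(N)\,dN\otimes dN\leq N^{-1}\nabla^2N+C\eta h,
\end{equation}
where $C$ is independent of $\eta$ and $\sigma$. In view of \eqref{eq:ricci}, we can fix $\eta$ so that $\Ric(h,G)>\lambda$ on the collar for all $\sigma$.

Let $0\leq\zeta\leq1$ be supported in the collar and equal to $1$ near the horizon, and set $F=tN+\zeta(G-tN)$. On the part of the collar where $\zeta\neq1$ the function $N$ has a positive lower bound, so that $F=tN+\sigma c\zeta$ there when $\sigma$ is small. This tends smoothly to $tN$ as $\sigma\to0$. Hence $F$ has all the stated properties for small $\sigma$.
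\end{proof}

\section{The Local Surgery}\label{sec:model}

In this section we create a horizon around an arbitrary interior point $p$. Fix coordinates $x\in\R^m$ centered at $p$ with $h_{ab}(0)=\delta_{ab}$, and put $r=|x|$. Fix also a smooth nonincreasing function $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The main step is to turn $p$ into the center of a de Sitter region. Notice that this makes $p$ a critical point of the lapse, however large the original gradient may be.

\begin{lemma}\label{lem:dS}
Suppose that $\Ric(h,N)>\lambda$. Let $U$ be a neighborhood of $p$ and let $\eps>0$. Then there is a pair $(\tilde h,\tilde N)$ with $\Ric(\tilde h,\tilde N)>\lambda$, which agrees with $(h,N)$ outside a compact subset of $U$, and whose associated metric satisfies $e^{-\eps}g\leq\tilde g\leq e^{\eps}g$. Near $p$ it equals $(c^2h_V,c'N_V)$ with $V=1-\beta r^2$, for some positive constants $c,c',\beta$.
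\end{lemma}

\begin{proof}
We may assume that $N(p)=1$. Fix $\beta>0$ with $m\beta>\lambda$, and let $g_0$ be the metric of the corresponding de Sitter pair in the coordinates $(x,\theta)$. For small $\rho>0$ set
\[
g_\rho=g+\chi(r/\rho)(g_0-g).
\]
This is again the metric of a pair. We work on a fixed small coordinate ball, and $C$ denotes constants that do not depend on $\rho$ or on the parameters $r_0$, $\tau$ below. Both $g$ and $g_0$ equal $|dx|^2+d\theta^2$ at $x=0$. Therefore the components of $g_\rho$ differ from those of this flat metric by at most $Cr$, their first derivatives are bounded by $C$, and their second derivatives by $C/\rho$. In particular
\begin{equation}\label{eq:cost}
\Ric_{g_\rho}\geq-C\rho^{-1}g_\rho\qquad\text{on }\{\rho\leq r\leq2\rho\},
\end{equation}
while $g_\rho$ coincides with $g_0$ or $g$ off this annulus. Since the Christoffel symbols are bounded, comparison with the flat metric gives
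\begin{equation}\label{eq:r}
|dr|^2\leq1+Cr,\qquad\nabla^2r\geq-Cg_\rho,\qquad\Delta r\geq\frac{m-1}{r}-C.
\end{equation}
Here, and for the rest of the proof, norms and derivatives refer to $g_\rho$.

For a function $u=u(r)$, the conformal change formula in dimension $m+1$ reads $\Ric_{e^{-2u}g_\rho}=\Ric_{g_\rho}+T$, where
\begin{equation}\label{eq:T}
\begin{split}
T={}&u''\left[(m-1)dr^2+|dr|^2g_\rho\right]+u'\left[(m-1)\nabla^2r+(\Delta r)g_\rho\right]\\
&+(m-1)(u')^2\left[dr^2-|dr|^2g_\rho\right].
\end{split}
\end{equation}
Assume that
\begin{equation}\label{eq:u}
0\leq u'\leq r^{-1/2},\qquad\quad u''\geq-\frac{u'}{2r}.
\end{equation}
The first bracket in \eqref{eq:T} lies between $0$ and $m|dr|^2g_\rho$. Using \eqref{eq:r} we find that
\[
T\geq\frac{u'}{r}\left(-\frac m2+(m-1)-C\sqrt r\right)g_\rho .
\]
Since $m\geq3$, we may fix $0<r_0<\frac12$, independently of $\rho$ and with $\{r\leq2r_0\}\subset U$, so that \eqref{eq:u} implies
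\begin{equation}\label{eq:gain}
T\geq\frac{u'}{4r}\,g_\rho\qquad\text{for }r\leq r_0.
\end{equation}

For $0<\tau\leq1$ and $2\rho<r_0$ define
\begin{equation}
u(r)=-\tau\int_r^\infty\bigl(1-\chi(2s/\rho)\bigr)\,\chi(s/r_0)\,s^{-1/2}\,ds,\qquad\quad\tilde g=e^{-2u}g_\rho.
\end{equation}
Then $u$ is constant for $r\leq\rho/2$, vanishes for $r\geq2r_0$, and satisfies $|u|\leq2\tau$. On $(0,r_0]$ the function $r^{1/2}u'$ is nondecreasing with values in $[0,\tau]$, so that \eqref{eq:u} holds and $T\geq0$. On $[r_0,2r_0]$ neither $u$ nor $g_\rho$ depends on $\rho$, and $T\geq-C'\tau g_\rho$ for a constant $C'$ independent of $\rho$ and $\tau$.

Choose $\lambda'\in(\lambda,m\beta]$ with $\Ric_g\geq\lambda'g$ on $\{r\leq2r_0\}$. At points of this ball outside the annulus in \eqref{eq:cost}, we have
\[
\Ric_{\tilde g}\geq(\lambda'-C'\tau)e^{2u}\tilde g .
\]
Fix $\tau<\eps/8$ so small that the right-hand side exceeds $\lambda\tilde g$ for every $\rho$. On the annulus $u'=\tau r^{-1/2}$, so that \eqref{eq:cost} and \eqref{eq:gain} give
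\begin{equation}
\Ric_{\tilde g}\geq\left(\frac\tau4(2\rho)^{-3/2}-C\rho^{-1}\right)e^{2u}\tilde g.
\end{equation}
The coefficient tends to $+\infty$ as $\rho\to0$. Thus $\Ric_{\tilde g}>\lambda\tilde g$ everywhere when $\rho$ is small. The bound $e^{-\eps}g\leq\tilde g\leq e^\eps g$ also holds for small $\rho$, since $g_\rho\to g$ uniformly. Finally, $\tilde g$ is the metric of a pair, and is a constant multiple of $g_0$ for $r\leq\rho/2$.
\end{proof}

\begin{remark}\label{rem:base}
The proof applies equally to $h$ alone, without the circle. The three coefficients $m-1$ in \eqref{eq:T} are then replaced by $m-2$, and \eqref{eq:gain} continues to hold. Hence a metric with $\Ric_h>0$ may be given constant positive curvature near $p$ by a $C^0$-small local change that preserves $\Ric_h>0$. Deformations of this kind are well known, see \cite{GY}.
\end{remark}

\begin{prop}\label{prop:drill}
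Suppose that $\Ric(h,N)>\lambda$, let $p$ be an interior point, and let $0<\eps\leq1$. Inside any neighborhood of $p$ there are concentric coordinate balls $D\Subset U$ about $p$, and a pair $(h',N')$ on the complement of $D$, with the following properties.
\begin{enumerate}[(i)]
\item $\Ric(h',N')>\lambda$, the sphere $\partial D$ is a horizon, and $(h',N')=(h,N)$ outside a compact subset of $U$.
\item Outside $\overline D$ we have $h'\geq e^{-\eps}h$, $N'\leq e^\eps N$, and
\[
e^{-\eps}N\,dv_h\leq N'\,dv_{h'}\leq e^\eps N\,dv_h.
\]
\item The intrinsic diameters of $(\overline U,h)$ and $(\overline U\setminus D,h')$ are less than $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U=\{r<R\}$, where $R$ is small enough that $h\leq2|dx|^2$ on $U$, and apply Lemma \ref{lem:dS} with $\eps/n$ in place of $\eps$. Choose $0<b<R/3$ such that the resulting pair is de Sitter, up to the factors $c$ and $c'$, on $\{r\leq3b\}$, and such that $\beta r^2\leq1/6$ there. On this ball replace $1-\beta r^2$ by
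\begin{equation}
V=1-\beta r^2-\mu\,\chi(r/b)\,r^{2-m},
\end{equation}
where $\mu>0$ is small. Since $\chi$ is nonincreasing,
\[
(r^{m-2}V)'\geq r^{m-3}(m-2-m\beta r^2)\geq\tfrac12(m-2)r^{m-3}.
\]
Therefore $V$ has exactly one zero $a$, this zero is simple, and $a<b$ for small $\mu$. Set $D=\{r<a\}$. For $a<r\leq b$ the new pair is Einstein with the same constant as before, while for $b\leq r\leq2b$ it converges smoothly to the old one as $\mu\to0$. This proves (i). Property (ii) follows from Lemma \ref{lem:dS}, because decreasing $V$ increases $h_V$, decreases $N_V$, and preserves $N_V\,dv_{h_V}$.

Integrating the last inequality from $a$ gives $V\geq\frac12(1-a/r)$, and so
\begin{equation}\label{eq:length}
\int_a^{r_1}V^{-1/2}\,dr\leq\sqrt{2r_1}\int_a^{r_1}(r-a)^{-1/2}\,dr\leq3r_1\qquad\text{for }a<r_1\leq3b.
\end{equation}
Every point of $\overline U\setminus D$ can be joined radially to $\partial U$. It follows that both diameters in (iii) are bounded by a universal multiple of $R$, which may be taken as small as we like.
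\end{proof}

\section{Topology of the Limit Space}\label{sec:limit}

We first record the properties of perforations that were used in Section \ref{sec:main}; compare \cite{Zhou1}.

\begin{lemma}\label{lem:topology}
If $O$ is a nonempty open subset of a perforation $X=E\setminus\bigcup_jD_j$, then the image of $H_{m-1}(O;\Z)\to H_{m-1}(X;\Z)$ has infinite rank. In particular, $X$ has no manifold points.
\end{lemma}

\begin{proof}
Let $x\in O$. If a neighborhood of $x$ in $E$ met only finitely many $D_j$, then by density it would be covered by finitely many of the disjoint closed balls $\overline D_j$. A smaller neighborhood would lie in one of them, contrary to $x\notin D_j$. The condition on diameters now shows that every neighborhood of $x$ contains infinitely many $\overline D_j$. Hence $O$ contains infinitely many of the spheres $\partial D_j$.

It remains to see that any finite collection of these spheres is linearly independent in $H_{m-1}(X)$. Let $P$ consist of their centers, together with the center of one further ball. Then $X\subset E\setminus P$, and there is an exact sequence
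\[
H_m(E)\to H_m(E,E\setminus P)\cong\Z^P\to H_{m-1}(E\setminus P),
\]
in which the generators of $\Z^P$ are sent to the corresponding spheres. As $E$ is connected, the image of the first map is either zero or is generated by a vector with all entries $\pm1$. In neither case does it contain a nonzero vector which vanishes at the extra center. This proves independence. A manifold point would have a contractible neighborhood, and so there are none.
\end{proof}

The surgery will now be iterated. Let $(h_0,N_0)$ be a pair with $\Ric(h_0,N_0)>\lambda$ on a connected manifold $A$ without boundary, and take $\eps_j>0$ with $\sum_j\eps_j\leq1$. Let $W_1,W_2,\ldots$ be a basis of nonempty open subsets of $A$. Suppose that $(h_{j-1},N_{j-1})$ has been defined on $A\setminus(D_1\cup\dots\cup D_{j-1})$. Pick a point outside $\overline D_1\cup\dots\cup\overline D_{j-1}$, lying in $W_j$ if possible. Applying Proposition \ref{prop:drill} at this point with parameter $\eps_j$ produces $(h_j,N_j)$ and balls $D_j\Subset U_j\Subset A\setminus\bigcup_{i<j}\overline D_i$. Each $W_j$ meets one of $D_1,\ldots,D_j$, so that $\bigcup_jD_j$ is dense in $A$. By taking the $U_j$ sufficiently small we arrange that their $h_0$-diameters tend to zero, and that $A\setminus\bigcup_jD_j$ has positive $h_0$-volume. Property (ii) gives
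\begin{equation}\label{eq:uniform}
h_j\geq e^{-1}h_0,\qquad N_j\leq eN_0,\qquad e^{-1}N_0\,dv_{h_0}\leq N_j\,dv_{h_j}\leq eN_0\,dv_{h_0}.
\end{equation}

Property (iii) will be used in the following way. Consider a path at stage $j-1$ whose endpoints lie outside $D_j$. The portion between its first and last points in $\overline U_j$ can be replaced by a path in $\overline U_j\setminus D_j$ of $h_j$-length less than $\eps_j$. We refer to this as a \emph{detour}. It produces a path at stage $j$, and adds at most $\eps_j$ to the length. In the same manner, a path at stage $j$ can be converted into one at stage $j-1$.

\begin{prop}\label{prop:limit}
Let $(h_0,N_0)$ be a pair with $\Ric(h_0,N_0)>\lambda$ on a compact connected $m$-manifold $B_0$, whose boundary is empty or consists of horizons. For each $\eps>0$ there are smooth closed $n$-manifolds $(M_j,g_j)$ with $\Ric_{g_j}>\lambda$, converging to a space $X$ of rectifiable dimension $m$, which is homeomorphic to a perforation of $B_0$ and satisfies $d_{GH}(X,B_0)<\eps$. Here $M_j=\partial(B_j\times\mathbb D^2)$, where $\mathbb D^2$ is the closed disk and $B_j$ is $B_0$ with $j$ open balls removed.
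\end{prop}

\begin{proof}
Perform the iteration in the interior of $B_0$, with $2\sum_j\eps_j<\eps$. Let $d_j$ be the distance of $h_j$ on $B_j=B_0\setminus(D_1\cup\dots\cup D_j)$, and let $X=\bigcap_jB_j$. Detours show that
\begin{equation}\label{eq:cauchy}
|d_j-d_{j-1}|\leq\eps_j\qquad\text{on }B_j\times B_j.
\end{equation}
Hence $d_j$ converges uniformly on $X\times X$ to a pseudometric $d$, which is continuous in the topology inherited from $B_0$. By \eqref{eq:uniform} we have $d\geq e^{-1/2}d_0$. Therefore $d$ is a metric, and $(X,d)$ is homeomorphic to the perforation $X\subset B_0$.

A point $y\in B_j\setminus X$ lies in some $D_i$ with $i>j$, and $d_{i-1}(y,\partial D_i)\leq\eps_i$. Since $\partial D_i\subset X$, it follows from \eqref{eq:cauchy} that $d_j(y,X)\leq\sum_{i>j}\eps_i$. We conclude that
\begin{equation}
d_{GH}\bigl((B_j,d_j),(X,d)\bigr)\leq2\sum_{i>j}\eps_i\qquad\text{for all }j\geq0.
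\end{equation}

Next apply Lemma \ref{lem:close} to all horizons of $(h_j,N_j)$. By choosing first $t=t_j$ and then $\delta$ small, we obtain a lapse $F_j$ with
\begin{equation}\label{eq:F}
t_jN_j\leq F_j\leq\frac1j,\qquad\quad\int_{B_j}F_j\,dv_{h_j}\leq2t_j\int_{B_j}N_j\,dv_{h_j}\leq\frac1j.
\end{equation}
Collapsing the circles over $\partial B_j$ turns $B_j\times S^1$ into $M_j=\partial(B_j\times\mathbb D^2)$, on which $g_j=h_j+F_j^2d\theta^2$ is smooth. The inequality $\Ric_{g_j}>\lambda$ holds also over the horizons, since $g_j$ is Einstein near them. The quotient of $M_j$ by the circle action is $(B_j,d_j)$, and the orbits have length at most $2\pi/j$. Thus $M_j\to X$.

Let $k$ be the rectifiable dimension of $X$. As $\vol M_j\to0$, we have $k\leq m$. On the other hand, \eqref{eq:uniform} and \eqref{eq:F} show that the normalized volume measure of $M_j$, pushed forward to $B_0$, is at least $c\,\mathbf 1_XN_0\,dv_{h_0}$ with $c>0$ independent of $j$. The projections $M_j\to B_0$ converge uniformly to the inclusion of $X$, so that any limit measure $\nu$ has the same lower bound. A set of full $\nu$-measure therefore has positive $h_0$-volume. Because $d\geq e^{-1/2}d_0$, its Hausdorff dimension with respect to $d$ is at least $m$. Hence $k\geq m$.
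\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Take for $(h_0,N_0)$ the de Sitter pair on $0\leq r\leq\beta^{-1/2}$, with $\beta$ slightly larger than $1$. The base $B_0$ is a round hemisphere of radius $\beta^{-1/2}$, its boundary is a horizon, and $\Ric=m\beta>n-1$. Now apply Proposition \ref{prop:limit}. The manifold $B_j$ is a boundary connected sum of $j$ copies of $S^{m-1}\times[0,1]$, and so $\partial(B_j\times\mathbb D^2)=\#_j(S^{m-1}\times S^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
If $k=d$ the limit is noncollapsed, and the statement is due to Cheeger-Colding \cite{CC1}. If $k=0$ the limit is a point. If $k=1$ or $k=2$ it is a topological $k$-manifold, possibly with boundary, by \cite{KL} and \cite{BD} respectively. If $3\leq k\leq d-1$, take the manifolds of Theorem \ref{thm:sphere} in dimension $k+1$, and multiply them by flat $(d-k-1)$-tori whose diameters tend to zero.
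\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
When $\lambda<0$, Proposition \ref{prop:limit} applies directly to the pair $(h,1)$. When $\lambda=0$ this pair has $\cS=0$, and one horizon must be supplied before the strict inequality can hold. For this we use the vacuole of Einstein and Straus \cite{ES}.

By Remark \ref{rem:base} we may assume that $h=h_V$ near some point, with $V=1-\beta_0r^2$ and $\beta_0>0$. For small $b>0$ set
\[
\beta=\frac{m-2}{m}\,\beta_0,\qquad\quad\mu=\frac2m\,\beta_0b^m.
\]
Then $V_{\beta,\mu}(b)=1-\beta_0b^2$ and $V_{\beta,\mu}'(b)=0$. Moreover $V'_{\beta,\mu}>0$ on $(0,b)$, so there is a single simple zero $a$ in this interval. Remove $\{r<a\}$ to obtain $B_0$. On $a\leq r\leq b$ use the pair given by $V_{\beta,\mu}$, with lapse normalized to equal $1$ at $r=b$, and elsewhere use $(h,1)$. Denote the result by $(h_0,N)$. As functions of radial arclength, $r$ and $N$ are $C^1$ and piecewise smooth across $r=b$. On both sides of this sphere $\cR$ has a positive lower bound, while $\cS=m\beta$ on the inside and $\cS=0$ on the outside. By the estimate \eqref{eq:length} the inner region has diameter $O(b)$, and so $B_0$ is Gromov-Hausdorff close to $B$.

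Since $B_0$ is connected with nonempty boundary, it carries a smooth function $f$ with no critical points. For large $L$ we have $\Delta e^{Lf}>0$ on $B_0$. Fix $a'\in(a,b)$, and a cutoff $\zeta$ that vanishes near the horizon and equals $1$ outside $\{r<a'\}$. For small $\tau>0$, the lapse $N_0=N-\tau\zeta e^{Lf}$ then gives positive lower bounds for both $\cR$ and $\cS$. Finally, mollify the two radial functions $r$ and $N$ near the sphere $r=b$. The mollifications converge in $C^1$, and \eqref{eq:ricci} is affine in their second derivatives with coefficients depending continuously on the lower order terms. Positivity is therefore preserved, and Proposition \ref{prop:limit} applies to the resulting smooth pair. A perforation of $B_0$ is also a perforation of $B$, which completes the proof.
\end{proof}

\section{Asymptotic Cones}\label{sec:cone}

To prove Theorem \ref{thm:cone} we will place rescaled copies of the holes in a convex hypersurface whose circle orbits grow sublinearly. Fix $0<\alpha<1$, write $x=(x',x_m)\in\R^m$, and set
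\[
\cC=\{x_m>|x'|\},\qquad Q=x_m^2-|x'|^2,\qquad A=\cC\cap\{1<x_m<2\}.
\]
The function $\sqrt Q$ is concave on $\cC$. Its Hessian degenerates only in the radial direction, along which its derivative is nonzero. Hence $Q^{\alpha/2}$ has negative definite Hessian, and the pair $(h_0,N_0)=(|dx|^2,Q^{\alpha/2})$ has positive Ricci curvature by \eqref{eq:ricci}. Applying the iteration of Section \ref{sec:limit} on $A$, with $\lambda=0$, yields balls $D_j\Subset U_j\Subset A$ and pairs $(h_j,N_j)$. The space
\begin{equation}
Z=\overline\cC\setminus\bigcup_{l\in\Z}\bigcup_{j\geq1}2^lD_j
\end{equation}
is a perforation of $\overline\cC$.

The background manifold is the graph
\begin{equation}
\Sigma=\left\{(x,y)\in\R^m\times\R^2: x_m=\sqrt{|x'|^2+\phi(y)^2}\right\},\qquad\phi(y)=(1+|y|^2)^{1/(2\alpha)}.
\end{equation}
The function $\phi$ is positive with positive definite Hessian. It follows from the chain rule that $|(x',\phi(y))|$ also has positive definite Hessian, since a null vector would have $dy=0$ and $(dx',0)$ parallel to $(x',\phi)$. Thus $\Sigma$ is a complete $n$-manifold of positive sectional curvature. Under rotation of $y$, it is described by the pair
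\[
\bar N=\sqrt{Q^\alpha-1},\qquad\bar h=|dx|^2+d\bar N^2,\qquad\text{on }E=\cC\cap\{Q\geq1\}.
\]
As $\Sigma$ bounds a convex set, $E$ is convex and $\bar N$ is concave. Also $0\leq\bar N\leq x_m^\alpha$. The straight segment between two points $x,\tilde x\in E\cap\{x_m\leq R\}$ therefore satisfies
\begin{equation}\label{eq:segment}
\operatorname{length}_{\bar h}[x,\tilde x]\leq|x-\tilde x|+2R^\alpha.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We begin by constructing the manifold. After pulling back by $x\mapsto2^lx$ and multiplying by $4^{-l}$, the metric of $\Sigma$ becomes $\bar h^l+t_l^2(\bar N^l)^2d\theta^2$, where
\[
t_l=2^{-(1-\alpha)l},\qquad\bar N^l=\sqrt{Q^\alpha-4^{-\alpha l}},\qquad\bar h^l=|dx|^2+t_l^2(d\bar N^l)^2.
\]
As $l\to\infty$, the pairs $(\bar h^l,\bar N^l)$ converge smoothly to $(h_0,N_0)$ on compact subsets of $\cC$. For each $j$ choose $\zeta_j\in C_c^\infty(A)$, with $0\leq\zeta_j\leq1$ and $\zeta_j=1$ near $\overline U_1\cup\dots\cup\overline U_j$, and consider
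\begin{equation}\label{eq:glue}
\zeta_j\,(h_j,N_j)+(1-\zeta_j)\,(\bar h^l,\bar N^l).
\end{equation}
On the part of $\operatorname{supp}\zeta_j$ where $\zeta_j<1$, this converges smoothly to $(h_0,N_0)$ as $l\to\infty$. Hence there are integers $0<l_1<l_2<\cdots$ such that for $l\geq l_j$ the pair \eqref{eq:glue} is defined and has positive Ricci curvature, $\bar h^l\leq2|dx|^2$ on $\operatorname{supp}\zeta_j$, and $t_l\kappa\leq1$ at its $j$ horizons. For $l\geq l_1$ let $j(l)$ be the largest $j$ with $l_j\leq l$. Apply Lemma \ref{lem:close} to \eqref{eq:glue} with $j=j(l)$ and $t=t_l$, inside the region where $\zeta_j=1$. We take $\delta\leq t_l$ so small that the volume over $\operatorname{supp}\zeta_j$ is at most doubled. After scaling back, use the result in place of the metric of $\Sigma$ over the slab $2^lA$.

These changes have disjoint and locally finite supports, and so produce a smooth manifold $(M,g)$ with $\Ric_g>0$. The orbit projection is a proper map $\pi\colon M\to\R^m$ with image
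\[
\pi(M)=E\setminus\bigcup_{l\geq l_1}\bigcup_{j\leq j(l)}2^lD_j .
\]
By \eqref{eq:uniform} it is $2$-Lipschitz, so that $M$ is complete, and the orbit over $x$ has length at most $C|x|^\alpha$.

Next we estimate distances. For $J\geq0$, let $h^{[J]}$ be the orbit space metric obtained by performing only the first $J$ surgeries in each slab. That is, $h_{j(l)}$ is replaced by $h_{\min\{J,j(l)\}}$ in \eqref{eq:glue}, with the cutoff unchanged. Note that $h^{[0]}\leq\bar h$. Let $\gamma$ be a path in the domain of $h^{[J]}$, contained in $\{x_m\leq R\}$, which joins $\pi(z)$ to $\pi(\tilde z)$. It meets only slabs with $2^l<R$. A detour through $2^l\overline U_j$ stays within its slab and costs at most $2^l\eps_j$. Making these detours successively for $j>J$, and then moving along one orbit, we obtain
\begin{equation}\label{eq:detour}
d_g(z,\tilde z)\leq\operatorname{length}_{h^{[J]}}\gamma+2R\sum_{j>J}\eps_j+CR^\alpha.
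\end{equation}
The case $J=0$, together with \eqref{eq:segment} and the fact that $|\pi|\geq1$, gives
\begin{equation}\label{eq:proper}
\tfrac12|\pi(z)-\pi(o)|\leq d_g(o,z)\leq C|\pi(z)|.
\end{equation}

We can now verify \eqref{eq:growth}. The part of $\Sigma$ over $\{x_m\leq R\}$ lies in the boundary of a convex body contained in $\{|x|\leq2R,\ |y|\leq R^\alpha\}$, and so has volume at most $CR^{m+\alpha}$. By \eqref{eq:uniform}, the modified part of the $l$th slab has volume at most $Ct_l2^{l(m+1)}=C2^{l(m+\alpha)}$. Conversely, fix a compact set $K\subset A\setminus\bigcup_jD_j$ of positive measure. Again by \eqref{eq:uniform}, the volume over $2^lK$ is at least $C^{-1}2^{l(m+\alpha)}$ for large $l$. These bounds and \eqref{eq:proper} imply \eqref{eq:growth}.

Finally, let $Y$ be an asymptotic cone of $M$. After passing to a subsequence and rescaling $Y$ by a constant, we may assume that it is defined by radii $R_i\to\infty$ which are powers of $2$. The maps $\pi_i=R_i^{-1}\pi$ are $2$-Lipschitz on $(M,R_i^{-2}g)$, and a subsequence converges to a Lipschitz map $\pi_\infty\colon Y\to\R^m$. This map is proper by \eqref{eq:proper}. We claim that it is a bijection onto $Z$, and thus a homeomorphism.

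Since $j(l)\to\infty$, each open ball $2^lD_j$ is disjoint from $\pi_i(M)$ for large $i$, so that $\pi_\infty(Y)\subset Z$. Each point of $Z\cap\cC$ belongs to $\pi_i(M)$ for large $i$, and hence to $\pi_\infty(Y)$ by \eqref{eq:proper}. Moreover $Z\cap\cC$ is dense in $Z$. Indeed, the intersection of $\cC$ with a ball centered on $\partial\cC$ is connected, and cannot be covered by disjoint open balls with compact closure in $\cC$. As $\pi_\infty(Y)$ is closed, it equals $Z$.

To prove injectivity, suppose that $\pi_i(z_i)$ and $\pi_i(\tilde z_i)$ tend to the same point $x\in Z$. We must show that $R_i^{-1}d_g(z_i,\tilde z_i)\to0$. For $x=0$ this follows from \eqref{eq:proper}. Otherwise fix $J$. If $x\in\partial\cC$, then a neighborhood of $x$ avoids all the sets $2^l\overline U_j$ with $j\leq J$ and $l\in\Z$. By \eqref{eq:segment}, the segment from $\pi(z_i)$ to $\pi(\tilde z_i)$ then has $h^{[J]}$-length $o(R_i)$. If $x\in\cC$, then near $x$ and for large $i$, the rescaled metrics $h^{[J]}$ have a common domain and are at most twice a fixed metric, namely the one formed from the dilated copies of $h_J$. This fixed metric induces the usual topology, so there is again a path of $h^{[J]}$-length $o(R_i)$ between the two points. In both cases the path lies in $\{x_m\leq2|x|R_i\}$ for large $i$, and \eqref{eq:detour} yields
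\[
\limsup_{i\to\infty}R_i^{-1}d_g(z_i,\tilde z_i)\leq4|x|\sum_{j>J}\eps_j .
\]
Letting $J\to\infty$ establishes the claim. Hence $Y$ is homeomorphic to $Z$, which has no manifold points by Lemma \ref{lem:topology}.
\end{proof}

\end{document}
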